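\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{anysize}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\kappa}{\varkappa}

\newcommand{\dd}{\mathbf d}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Betti numbers of fibers of a map from the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
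Every continuous map from the $d$-dimensional torus to a metric space of dimension $m$ has a fiber whose Betti numbers add up to at least $c(m)\,2^d/(d+1)^{4m+3}$. For every fixed $m$ this is sharp up to the polynomial factor.
\end{abstract}

\maketitle

\section{Introduction}

By Lebesgue's theorem, a cube cannot be covered by small sets with low multiplicity. Matdinov~\cite{matd} and Karasev~\cite{kar} proved a version in which size means volume: if the $n^d$ cells of a $d$-dimensional cube are colored so that at most $m+1$ colors meet at any point, then some color occupies at least a constant times $n^{d-m}$ cells. From this Matdinov derived a version in which size is topological. In an open covering of the torus $T^d$ of multiplicity at most $m+1$, the first homology of one of the sets has image of rank at least $d-m$ in $H_1(T^d)$, just as for a subtorus $T^{d-m}$. For fibers of maps $T^d\to\mathbb R^m$ this bound was also obtained by Alagalingam~\cite{ala}.

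Does the comparison with a subtorus survive in higher degrees? For a compact space $Z$ let $b_i(Z)$ be the dimension of its real \v Cech cohomology in degree $i$, and let $b(Z)=\sum_i b_i(Z)$. Thus $b(T^{d-m})=2^{d-m}$. The problem of bounding the homology of fibers from below was put forward by Gromov~\cite{grom2009,grom2010}, and the torus is its basic example. For maps $T^d\to\mathbb R$ and every $\ell<d/2$ he found a fiber with $b_\ell\ge(1-2\ell/d)\binom d\ell$, which gives a lower bound of order $2^d/d$ for $b$. For targets of dimension $m$ his cup product argument gives a fiber with $b\ge 2^{\lfloor d/(m+1)\rfloor}$.

We show that the true base of the exponent is $2$ for every $m$:

\begin{theorem}
\label{main}
For every $m\ge0$ there is $c(m)>0$ with the following property. Let $X$ be the torus $T^d$ or, more generally, a compact subset of a Euclidean space that has $d$ real \v Cech cohomology classes of odd degrees with nonzero product. Then for every continuous map $f$ from $X$ to a metric space $Y$ of covering dimension at most $m$ there is $y\in Y$ such that
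$$
b(f^{-1}(y))\ge c(m)\,\frac{2^d}{(d+1)^{4m+3}}.
$$
\end{theorem}

\begin{remark}
The fibers of the projection $T^d\to T^m$ have $b=2^{d-m}$. Composing it with the coordinatewise cosine, we get a map to $\mathbb R^m$ with $b\le 2^d$ for all fibers. We make no attempt to optimize $c(m)$ or the power of $d+1$, and we do not know whether the polynomial factor can be removed.
\end{remark}

\begin{remark}
\label{restriction}
The cohomological bounds quoted above are bounds for the rank of the restriction $H^*(T^d)\to \check H^*(f^{-1}(y))$. For $m\ge2$ no bound of this kind can imply Theorem~\ref{main}, because of the following well-known example. The vertices of a barycentric subdivision of $T^d$ are of $d+1$ types. Divide the types into $m+1$ nearly equal groups and take the corresponding simplicial map to the $m$-simplex. Every fiber deforms in $T^d$ into the subcomplex spanned by one of the groups, which has dimension at most $d/(m+1)$. So the restriction has rank at most $\sum_{\ell\le d/3}\binom d\ell<1.89^d$. For this map almost none of the cohomology found by Theorem~\ref{main} comes from the torus.
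\end{remark}

\begin{remark}
The theorem also applies to products of $d$ odd-dimensional spheres, to compact connected Lie groups of rank $d$, and to closed oriented manifolds that map to these spaces with nonzero degree.
\end{remark}

The proof follows the pattern of~\cite{matd,kar}, with the size of the support of a cochain replaced by the rank of a linear operator. Its final induction is Gromov's contraction argument~\cite{grom2010} in the form given in~\cite{kar}. Rank is not a sum of local contributions, so the averaging behind the filling inequalities of those papers is not available; Lemmas~\ref{tensor} and~\ref{filling} take its place. We also borrow twisted differentials from the theory of torus actions~\cite{ap}, the use of a generic cone point from algebraic shifting~\cite{kalai}, and the control of rank by interpolation from~\cite{bini}. The decomposition in the proof of Lemma~\ref{filling} is modeled on Hoeffding's decomposition of a statistic~\cite{hoef}.

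Section~\ref{corollaries-sec} contains consequences for coverings of the torus and of the cube, and for Betti numbers in a prescribed range of degrees.

\section{Proof of Theorem~\ref{main}}

We begin with two cochain complexes made of operators. Let $\Lambda=\bigoplus_\ell\Lambda^\ell$ be the real exterior algebra on generators $e_1,\ldots,e_d$. Denote by $x_i$ the left multiplication by $e_i$ and by $y_i$ the contraction with the dual covector. The products $x_{i_1}\cdots x_{i_p}y_{j_1}\cdots y_{j_q}$ with $p,q\le d$ span $\End\Lambda$. Square brackets denote graded commutators.

Let $\mathcal A^j$ be the space of homogeneous polynomials of degree $j$ in commuting variables $t_1,\ldots,t_d$ whose coefficients are operators on $\Lambda$ that raise the degree by $j$. Put
$$
\tau=\sum_i t_ix_i,\qquad \delta P=[\tau,P]=\tau P-(-1)^jP\tau\quad\text{for }P\in\mathcal A^j.
$$
Since $\tau^2=0$, this is a complex. We say that $P$ \emph{vanishes} on a subspace if all its coefficients do. It may help to note that the part of $\mathcal A^\bullet$ compatible with the $\mathbb Z^d$-grading is the cellular cochain complex of a $d$-cube whose vertices are the $2^d$ monomials of $\Lambda$.

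The second complex is the Amitsur complex of a finite-dimensional vector space $H$:
$$
\mathcal B^j(H)=\End(H)^{\otimes(j+1)}=\End(H^{\otimes(j+1)}),\qquad
\delta Q=\sum_{i=0}^{j+1}(-1)^{j+1-i}\epsilon_iQ .
$$
Here the tensor factors are numbered from $0$, and $\epsilon_i$ inserts the identity operator in position $i$. In both complexes the identity operator is a cocycle of degree $0$, denoted by $1$.

\begin{definition}
A \emph{splitting} in one of these complexes consists of a finite simplicial complex of dimension at most $m$ and, for each of its ordered $j$-simplices $c$, a $j$-cochain $P_c$ and a \emph{label} $\lambda(c)$. The cochains are antisymmetric in the vertices of $c$ and satisfy
\begin{equation}
\label{splitting-eq}
\sum_vP_v=1,\qquad \delta P_c=\sum_vP_{vc}.
\end{equation}
The label $\lambda(c)$ is a set of at most $m+1$ elements, it does not depend on the order of the vertices, and $\lambda(vc)\subseteq\lambda(c)$.
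\end{definition}

Here $vc$ is $c$ with the vertex $v$ put in front, and the terms in which $vc$ is not a simplex are omitted. In particular, $\delta P_c=0$ when $\dim c=m$.

Fix $\alpha\in(0,1)$; for Theorem~\ref{main} we only need $\alpha=1/2$. Let $K=\bigoplus_\ell K^\ell$ be a subspace of $\Lambda^{\otimes r}$ graded by the total degree. Define its \emph{deficiency} by
$$
\df K=\sum_\ell\alpha^\ell(1-\alpha)^{rd-\ell}\codim K^\ell ,
$$
where the codimension is taken in the part of degree $\ell$. The zero subspace has deficiency $1$. For $0\le\ell\le d$ put $N_\ell=\sup_y b(f^{-1}(y))$. If all the $d$ given classes have degree one, the proof also works with the smaller numbers
\begin{equation}
\label{graded-eq}
N_\ell=\sup_y\sum_{i=\ell-m}^{\ell}b_i(f^{-1}(y)).
\end{equation}
This variant is used only in Corollary~\ref{degrees}. We write $C(m)$ for constants that depend only on $m$.

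The proof has three steps:

\begin{itemize}
\item
from a map with homologically small fibers we construct a splitting in $\mathcal A^\bullet$ by operators of small rank;
\item
we transfer it to the Amitsur complex, losing only a polynomial factor in the relative rank;
\item
we show that the Amitsur complex has no splitting of small relative rank.
\end{itemize}

The following three lemmas make these steps precise.

\begin{lemma}
\label{topology}
Under the assumptions of Theorem~\ref{main} there are a splitting $(P_c)$ in $\mathcal A^\bullet$ and graded subspaces $K(\lambda)\subseteq\Lambda$ such that $P_c$ vanishes on $K(\lambda(c))$ and
$$
\codim K(\lambda)^\ell\le C(m)(d+1)^{m+1}N_\ell\quad\text{for all }\lambda\text{ and }\ell.
$$
\end{lemma}

\begin{lemma}
\label{tensor}
There is a cochain map $\kappa\colon\mathcal A^\bullet\to\mathcal B^\bullet(\Lambda)$ with $\kappa(1)=1$ whose values preserve the degree in each tensor factor, and which has the following property. For every graded $K\subseteq\Lambda$ and every $j$ there is a graded $K_j\subseteq\Lambda^{\otimes(j+1)}$ with $\df K_j\le(d+1)^{2j}\df K$, such that $\kappa(P)$ vanishes on $K_j$ whenever $P\in\mathcal A^j$ vanishes on $K$.
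\end{lemma}

\begin{lemma}
\label{rank-waist}
There is $\epsilon(m)>0$ with the following property. Let $H$ be a real vector space of dimension $n\ge1$, and let $(Q_c)$ be a splitting in $\mathcal B^\bullet(H)$. Suppose that for every $j$-simplex $c$ the operator $Q_c$ vanishes on a subspace $K_j(\lambda(c))\subseteq H^{\otimes(j+1)}$ that depends only on $j$ and the label. Then one of these subspaces has codimension greater than $\epsilon(m)n^{j+1}$.
\end{lemma}

Let us first deduce the theorem. Choose $\ell$ with $\binom d\ell\alpha^\ell(1-\alpha)^{d-\ell}\ge1/(d+1)$, and put $H=\Lambda^\ell$ and $n=\binom d\ell$. Take the splitting of Lemma~\ref{topology}. The restrictions of the operators $\kappa(P_c)$ to $H^{\otimes(j+1)}$, $j=\dim c$, form a splitting in $\mathcal B^\bullet(H)$. The codimension of $K(\lambda)_j\cap H^{\otimes(j+1)}$ in $H^{\otimes(j+1)}$ is at most
$$
\bigl(\alpha^\ell(1-\alpha)^{d-\ell}\bigr)^{-(j+1)}\df K(\lambda)_j\le n^{j+1}(d+1)^{3j+1}\df K(\lambda).
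$$
So Lemma~\ref{rank-waist} gives a label $\lambda$ with $\df K(\lambda)>\epsilon(m)(d+1)^{-3m-1}$, and hence
\begin{equation}
\label{main-eq}
\sum_{\ell=0}^d\alpha^\ell(1-\alpha)^{d-\ell}\min\left\{\binom d\ell,\ C(m)(d+1)^{m+1}N_\ell\right\}>\frac{\epsilon(m)}{(d+1)^{3m+1}}.
\end{equation}
For $\alpha=1/2$ the left hand side is at most $C(m)(d+1)^{m+2}2^{-d}\sup_y b(f^{-1}(y))$, and Theorem~\ref{main} follows. We now prove the lemmas.

\begin{proof}[Proof of Lemma~\ref{topology}]
Replacing $Y$ by $f(X)$, we assume that $Y$ is compact. By a form on a subset of $X$ we mean a section over this subset of the sheaf of smooth differential forms of the ambient Euclidean space. For a compact $Z\subseteq X$ these are the germs of forms along $Z$. Their complex $\Omega(Z)$, with the exterior derivative $\dd$, computes the real \v Cech cohomology of $Z$.

Represent the given classes by closed forms $\xi_1,\ldots,\xi_d$, and let $\iota\colon\Lambda\to\Omega(X)$ be the algebra homomorphism with $\iota(e_i)=\xi_i$. There is a linear map $\pi\colon\Omega(X)\to\Lambda$ that preserves parity and satisfies
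\begin{equation}
\label{retraction-eq}
\pi\iota=1,\qquad\pi\dd=0,\qquad\pi(\xi_i\wedge\omega)=e_i\wedge\pi(\omega).
\end{equation}
For the torus this is averaging over translations. In general, take a linear functional $\int$ on $\Omega(X)$ that equals $1$ on $\xi_1\wedge\dots\wedge\xi_d$ and vanishes on exact forms and on forms of all other degrees. The pairing $\int\iota(a\wedge a')$ on $\Lambda$ is nondegenerate, so $\pi$ can be defined by the condition $\int\iota(\pi(\omega)\wedge a)=\int\omega\wedge\iota(a)$ for all $a\in\Lambda$. Then (\ref{retraction-eq}) is immediate.

Let $R$ be the quotient of $\mathbb R[t_1,\ldots,t_d]$ by the ideal generated by the monomials of degree $m+2$. Its dimension $L$ is at most $(d+1)^{m+1}$. The operator $\dd_t=\dd+\sum_it_i\xi_i\wedge$ on $\Omega(Z)\otimes R$ has square zero. Put
$$
M(Z)=\Hom_{\mathbb R}(\Lambda,\Omega(Z)\otimes R),\qquad Du=\dd_tu-(-1)^{\deg u}u\tau,
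$$
extending all maps $R$-linearly. This complex is graded modulo $2$, with the $t_i$ in degree $0$. If the $\xi_i$ are $1$-forms, we use its grading by integers instead. We have $D\iota=0$. Denote by $\rk_\ell u$ the rank of the real linear map $u|_{\Lambda^\ell}$. We shall replace $\iota$ by a cohomologous cocycle that has small rank locally over $Y$.

First consider a single fiber $Z$. We claim that every $u\in M(Z)$ of degree $-j$, $0\le j\le m$, can be written as
\begin{equation}
\label{local-eq}
u=s+Dw,\qquad \rk_\ell s\le\rk_\ell Du+(m+2)LN_\ell\quad\text{for all }\ell.
\end{equation}
Choose an operator $\chi$ of degree $-1$ on $\Omega(Z)$ such that $p=1-[\dd,\chi]$ is a projection onto a space of representatives of the cohomology. The operator $\psi=1-[\dd_t,\chi]$ commutes with $\dd_t$ and equals $p+\nu$, where $\nu$ is linear in $t$, so that $\nu^{m+2}=0$. With $\chi'=\chi(1+\psi+\dots+\psi^{m+1})$ we have $[\dd_t,\chi']=1-\psi^{m+2}$, and therefore
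$$
u=\psi^{m+2}u+\chi'Du+D(\chi'u),\qquad\text{where}\quad\psi^{m+2}=\sum_{a=0}^{m+1}\psi^{m+1-a}p\,\nu^a.
$$
Each map $p\nu^au$ has rank at most $L\,b(Z)$. In the case of integer grading it sends $\Lambda^\ell$ to forms of degree $\ell-j$, so its rank on $\Lambda^\ell$ is at most $L\,b_{\ell-j}(Z)$. This proves (\ref{local-eq}). Only finitely many germs are involved, so the decomposition and its rank bound extend to the preimage of a neighborhood of the point $f(Z)$.

Now let $\{U_i\}$ be a finite open covering of $Y$ of multiplicity at most $m+1$. For a simplex $\sigma$ of its nerve let $U_\sigma=\bigcap_{i\in\sigma}U_i$. Consider the complex of antisymmetric \v Cech cochains $(u_\sigma)$, $u_\sigma\in M(f^{-1}U_\sigma)$, with the total differential $\check\delta+(-1)^{\dim\sigma}D$. We claim that for a suitable covering the constant $0$-cochain $\iota$ is cohomologous to a total cocycle $(u_\sigma)$ of degree $0$ with
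\begin{equation}
\label{cech-eq}
\rk_\ell u_\sigma\le C(m)LN_\ell\quad\text{for all }\sigma\text{ and }\ell.
\end{equation}
Suppose this has been achieved for the simplices of dimension less than $j$, where $0\le j\le m$. For a $j$-simplex $\sigma$ the cocycle condition expresses $Du_\sigma$ as a signed sum of the components on the facets of $\sigma$, or as zero if $j=0$. By (\ref{local-eq}), near every point of $U_\sigma$ we have $u_\sigma=s+Dw$, where $s$ satisfies (\ref{cech-eq}) with a larger constant.

Choose compact sets $U'_i\subseteq U_i$ whose interiors cover $Y$. Pass to a fine covering of multiplicity at most $m+1$, assigning to each of its sets a $U_i'$ that contains it, and pull the cocycle back. Each new component is zero or, up to sign, the restriction of an old one, so the bounds already obtained persist. If the covering is fine enough, then by compactness of the sets $\bigcap_{i\in\sigma}U_i'$ we have a decomposition $u_\sigma=s_\sigma+Dw_\sigma$ over the whole of each new $U_\sigma$ with $\dim\sigma=j$. Subtracting $(-1)^j$ times the total coboundary of $(w_\sigma)$ replaces these $u_\sigma$ by $s_\sigma$ and does not change the components of lower dimension. After $m+1$ such steps we get (\ref{cech-eq}).

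Take a smooth partition of unity $\{\rho_i\}$ on $X$ subordinate to $\{f^{-1}U_i\}$. Its Whitney forms~\cite{whitney}
$$
\omega_{i_0\ldots i_j}=j!\sum_{a=0}^j(-1)^a\rho_{i_a}\,\dd\rho_{i_0}\wedge\dots\wedge\widehat{\dd\rho_{i_a}}\wedge\dots\wedge\dd\rho_{i_j}
$$
are antisymmetric, are supported in $\supp\rho_{i_0}\cap\dots\cap\supp\rho_{i_j}$, and satisfy
\begin{equation}
\label{whitney-eq}
\sum_i\omega_i=1,\qquad\dd\omega_\sigma=\sum_i\omega_{i\sigma}.
\end{equation}
We also have $D(\omega\wedge u)=\dd\omega\wedge u+(-1)^{\deg\omega}\omega\wedge Du$. Hence $(u_\sigma)\mapsto\sum_\sigma\omega_\sigma\wedge u_\sigma$, with each simplex counted once, is a cochain map from the total complex to $M(X)$ that sends $\iota$ to $\iota$. For our cocycle this gives
$$
u=\sum_\sigma\omega_\sigma\wedge u_\sigma=\iota+Dw\quad\text{for some }w\in M(X).
$$

It remains to cut $u$ into pieces. The compact sets $f(\supp\rho_i)\subseteq U_i$ have multiplicity at most $m+1$. Choose a second finite open covering $\{V_v\}$ of $Y$ of multiplicity at most $m+1$, so fine that each $V_v$ meets at most $m+1$ of these compact sets. Its nerve will be the simplicial complex of the splitting. For a simplex $c$ of this nerve put
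$$
\lambda(c)=\Bigl\{i: f(\supp\rho_i)\text{ meets }\bigcap_{v\in c}V_v\Bigr\},\qquad\widetilde P_c=\pi\circ(\omega'_c\wedge u)\in\End\Lambda\otimes R,
$$
where the $\omega'_c$ are the Whitney forms of a partition of unity subordinate to $\{f^{-1}V_v\}$. By (\ref{retraction-eq}) we have $\pi\dd_t=\tau\pi$, so (\ref{whitney-eq}) and $Du=0$ give
$$
[\tau,\widetilde P_c]=\sum_v\widetilde P_{vc},\qquad\sum_v\widetilde P_v=1+[\tau,\pi w].
$$
For $j=\dim c$ let $P_c\in\mathcal A^j$ be the component of $\widetilde P_c$ that has degree $j$ in $t$ and raises the degree in $\Lambda$ by $j$. The commutator with $\tau$ raises both of these degrees by exactly one, and $R$ retains the polynomials of degree $m+1$. Therefore the $P_c$ satisfy (\ref{splitting-eq}).

The product $\omega'_c\wedge\omega_\sigma$ is zero unless $\sigma\subseteq\lambda(c)$. So $P_c$ vanishes on $K(\lambda(c))$, where
$$
K(\lambda)^\ell=\Lambda^\ell\cap\bigcap_{\sigma\subseteq\lambda}\ker u_\sigma .
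$$
There are at most $2^{m+1}$ simplices $\sigma\subseteq\lambda$, and (\ref{cech-eq}) gives the required bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{tensor}]
A cube can be contracted to any of its vertices. The idea is to perform all these contractions at once, using a second copy of $\Lambda$ to record the vertex.

Let $\Lambda'$ be a copy of $\Lambda$ with generators $e_i'$. Identify $\Lambda\otimes\Lambda'$ with the exterior algebra on the $2d$ generators $e_i,e_i'$, and denote its multiplication and contraction operators by $x_i,x_i',y_i,y_i'$. On polynomials in $t$ with coefficients in $\End(\Lambda\otimes\Lambda')$ we again put $\delta=[\tau,\cdot\,]$, with the same $\tau=\sum_it_ix_i$. For $s\in\mathbb R$ let $g_s$ be the automorphism of the exterior algebra given by
$$
g_s(e_i)=e_i+e_i',\qquad g_s(e_i')=(s-1)e_i+se_i'.
$$
For a polynomial $P(t)$ with coefficients in $\End\Lambda$ put $\Theta_s(P)=g_s(P(st)\otimes1)g_s^{-1}$. This is an algebra homomorphism, and
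$$
\Theta_s(x_i)=x_i+x_i',\qquad\Theta_s(y_i)=sy_i+(1-s)y_i',\qquad\Theta_s(t_i)=st_i.
$$
Since $\delta x_i=\delta x_i'=\delta y_i'=0$ and $\delta y_i=t_i$, a check on the generators gives $\delta\Theta_s=\Theta_s\delta$.

The odd operators $z_i=y_i-y_i'$ have zero graded commutator with the image of $\Theta_s$, and $\delta z_i=t_i$. Put $h_s(P)=\sum_iz_i\Theta_s(\partial P/\partial t_i)$. Then
$$
\delta h_s(P)+h_s(\delta P)=\sum_it_i\Theta_s(\partial P/\partial t_i)+\sum_iz_i\Theta_s([x_i,P])=\frac{\partial}{\partial s}\Theta_s(P).
$$
The second equality holds because both sides are even derivations along $\Theta_s$ that send $t_i,x_i,y_i$ to $t_i,0,z_i$ respectively.

Let $p_0,\ldots,p_d$ be the projections of $\Lambda\otimes\Lambda'$ onto its components of given degree in $\Lambda'$. The map $\Pi(B)=\sum_lp_lBp_l$ commutes with $\delta$. Define
$$
h=\Pi\int_0^1h_s\,ds\colon\ \mathcal A^j\to\mathcal A^{j-1}\otimes\mathcal A^0\qquad(j\ge1);
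$$
recall that $\mathcal A^0$ consists of the operators that preserve the degree. For $P\in\mathcal A^j$ we have $\Pi\Theta_1(P)=P\otimes1$, since the terms containing some $x_i'$ raise the degree in $\Lambda'$. If $j\ge1$ then $\Theta_0(P)=0$. If $j=0$ then $\Pi\Theta_0(P)=1\otimes P$: indeed, $\Theta_0(P)$ preserves the total degree, so its terms containing some $x_i$ lower the degree in $\Lambda'$. Thus
\begin{equation}
\label{homotopy-eq}
h\delta P=P\otimes1-1\otimes P\quad(j=0),\qquad h\delta P=P\otimes1-(\delta\otimes1)hP\quad(j\ge1).
\end{equation}

Put $\kappa(P)=P$ on $\mathcal A^0$, and inductively $\kappa=(\kappa\otimes1)h$ on $\mathcal A^j$ for $j\ge1$. The values of $\kappa$ on $\mathcal A^j$ lie in $(\mathcal A^0)^{\otimes(j+1)}$. The first formula in (\ref{homotopy-eq}) says that $\kappa\delta=\delta\kappa$ on $\mathcal A^0$. For $j\ge1$ the second formula and induction give
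$$
\kappa(\delta P)=\kappa(P)\otimes1-(\delta\otimes1)\kappa(P)=\delta\kappa(P).
$$

On $\mathcal A^j$ the map $\kappa$ is a composition of $j$ maps of the form $h\otimes1$. So it suffices to show that each of them increases the deficiency by a factor of at most $(d+1)^2$. Let $P\in\mathcal A^j\otimes\End(\Lambda^{\otimes r})$, $j\ge 1$, vanish on a graded subspace $K\subseteq\Lambda\otimes\Lambda^{\otimes r}$. Insert $\Lambda'$ as the second tensor factor. Then $(h_s\otimes1)P$ vanishes on $g_s(K\otimes\Lambda')$, which has the same deficiency as $K$.

As a function of $s$, the operator $(h_s\otimes1)P$ is $s^{j-1}$ times a polynomial of degree at most $d$. Hence its integral is a linear combination of its values at $s=1,\ldots,d+1$, and vanishes on
$$
K'=\bigcap_{s=1}^{d+1}g_s(K\otimes\Lambda').
$$
Finally, $(h\otimes1)P$ vanishes on $\bigcap_{l=0}^dp_l^{-1}(K')$. This subspace is graded, does not depend on $P$, and has deficiency at most $(d+1)^2\df K$.
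\end{proof}

For Lemma~\ref{rank-waist} we need some more notation. Let $F$ be the field of rational functions over $\mathbb R$ in the coordinates of vectors
$$
\phi_{i,a}\in F^n,\qquad 0\le i\le m+1,\quad 1\le a\le n,
$$
all these coordinates being independent indeterminates. From now on $H=F^n$, and dimensions and tensor products are taken over $F$. For each $i$ the vectors $\phi_{i,1},\ldots,\phi_{i,n}$ form a basis of $H$. Write $\phi_i=\phi_{i,1}$, and define subspaces $T_j\subseteq H^{\otimes j}$ by
$$
T_0=0,\qquad T_{j+1}=T_j\otimes H+H^{\otimes j}\otimes\phi_j .
$$
Thus $T_j$ is spanned by the product tensors that have $\phi_i$ in position $i$ for some $i<j$.

For $I\subseteq\{1,\ldots,n\}$ let $G_j(I)=\Sym(I)^{j+1}$, where the $i$-th factor, $0\le i\le j$, permutes the vectors $\phi_{i,a}$ with $a\in I$. This finite group acts on $F$ by automorphisms, and coordinatewise on the tensor powers of $H$. The action is semilinear. It preserves dimensions of subspaces and leaves invariant every subspace defined over $\mathbb R$. By Galois descent~\cite[Section~2.3]{gs}, a subspace is invariant under a subgroup if and only if it is defined over the fixed field of that subgroup. In particular, an invariant subspace of an invariant subspace has an invariant complement in it.

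The role of the filling inequality is played by the next statement.

\begin{lemma}
\label{filling}
Let $1\le j\le m$, $0<\theta<1$, and $1\in I'\subseteq I$, where $|I|\ge n/2$ and $|I\setminus I'|=\lfloor\theta n\rfloor$. For every $G_j(I)$-invariant subspace $S\subseteq H^{\otimes(j+1)}$ of dimension at most $\eta n^{j+1}$ there is a $G_{j-1}(I')$-invariant subspace $S'\subseteq H^{\otimes j}$ of dimension at most $\bigl(j\theta+2\eta(1+1/\theta)^j\bigr)n^j$ such that
\begin{equation}
\label{filling-eq}
z\otimes\phi_j\in S+T_j\otimes H\quad\Longrightarrow\quad z\in S'+T_j .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{rank-waist}]
Put $\eta_0=1/4$. For $j=1,\ldots,m$ choose first $0<\theta_j\le1/(2m)$ and then $\eta_j>0$ so small that
$$
2^{m+1}\bigl(\eta_j+j\theta_j+2\eta_j(1+1/\theta_j)^j\bigr)\le\eta_{j-1}.
$$
Let $\epsilon(m)=2^{-m-1}\eta_m$, and suppose that the conclusion fails. Transpose all the operators and extend the scalars to $F$. We get a splitting, still denoted by $(Q_c)$, in which the image of $Q_c$ lies in a subspace $E_j(\lambda(c))\subseteq H^{\otimes(j+1)}$ that is defined over $\mathbb R$ and has dimension at most $\epsilon(m)n^{j+1}$. For a subset $\lambda$ of a label that is not itself the label of a $j$-simplex, put $E_j(\lambda)=0$.

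Choose sets $\{1,\ldots,n\}=I_m\supseteq\dots\supseteq I_0\ni1$ with $|I_j\setminus I_{j-1}|=\lfloor\theta_jn\rfloor$. Each has at least $n/2$ elements. Define by descending induction
$$
S_m(\lambda)=\sum_{\mu\subseteq\lambda}E_m(\mu),\qquad S_{j-1}(\lambda)=\sum_{\mu\subseteq\lambda}\bigl(E_{j-1}(\mu)+S_j(\mu)'\bigr),
$$
where the prime denotes the result of Lemma~\ref{filling} for $I=I_j$ and $I'=I_{j-1}$. The subspace $S_j(\lambda)$ is $G_j(I_j)$-invariant, has dimension at most $\eta_jn^{j+1}$, contains $E_j(\lambda)$, and increases with $\lambda$. The pair $S_j(\lambda)$, $S_{j-1}(\lambda)$ satisfies (\ref{filling-eq}). Moreover,
\begin{equation}
\label{bottom-eq}
\phi_0\notin S_0(\lambda).
\end{equation}
Otherwise this invariant subspace of dimension at most $n/4$ would contain the independent vectors $\phi_{0,a}$ for all $a\in I_0$.

For a $j$-simplex $c$ put $q_c=Q_c(\phi_0\otimes\dots\otimes\phi_j)\in S_j(\lambda(c))$. For vectors in $H^{\otimes(j+1)}$ we write $\equiv$ for congruence modulo $T_j\otimes H$. Apply (\ref{splitting-eq}) to $\phi_0\otimes\dots\otimes\phi_{j+1}$. For $i\le j$ the operator $\epsilon_iQ_c$ leaves $\phi_i$ in position $i$, so only the last term of $\delta Q_c$ survives:
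$$
\sum_vq_v=\phi_0,\qquad q_c\otimes\phi_{j+1}\equiv\sum_vq_{vc}.
$$

By descending induction on $j=m,\ldots,1$ we construct vectors $a_c\in S_{j-1}(\lambda(c))$ for the $j$-simplices $c$, antisymmetric in the vertices, such that
$$
z_c:=q_c-\sum_va_{vc}\equiv a_c\otimes\phi_j .
$$
Suppose this is done in all dimensions greater than $j\ge0$, and let $\dim c=j$. Then $z_c$ is defined, and it lies in $S_j(\lambda(c))$ because $\lambda(vc)\subseteq\lambda(c)$. By antisymmetry,
$$
z_c\otimes\phi_{j+1}\equiv\sum_v(q_{vc}-z_{vc})=\sum_{v,w}a_{wvc}=0 .
$$
This means that $z_c\in T_{j+1}$, that is, $z_c\equiv z\otimes\phi_j$ for some $z\in H^{\otimes j}$. If $j\ge1$, then by (\ref{filling-eq}) we can choose $z$ in $S_{j-1}(\lambda(c))$. We take it as $a_c$ for one ordering of $c$ and extend by antisymmetry.

For $j=0$ we find that every $z_v$ is a multiple of $\phi_0$ lying in $S_0(\lambda(v))$. By (\ref{bottom-eq}) it is zero. On the other hand, $\sum_vz_v=\phi_0-\sum_{v,w}a_{wv}=\phi_0$, a contradiction.
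\end{proof}

Only Lemma~\ref{filling} is left. The vectors $z$ in (\ref{filling-eq}) form a small space modulo $T_j$, and the difficulty is to lift this space without losing its smallness after symmetrization.

\begin{proof}[Proof of Lemma~\ref{filling}]
A \emph{box} is a tuple $B=(B_0,\ldots,B_{j-1})$ of subsets of $I$. Let $T(B)\subseteq H^{\otimes j}$ be spanned by the product tensors that have, in some position $i$, a vector $\phi_{i,a}$ with $a\in B_i$. Put
$$
O(B)=\{z\in H^{\otimes j}: z\otimes\phi_j\in S+T(B)\otimes H\}\supseteq T(B).
$$
Both spaces increase with $B$. We have
\begin{equation}
\label{slice-eq}
\dim O(B)/T(B)\le2\eta n^j .
\end{equation}
Indeed, for $a\in I$ define $O^a(B)$ in the same way with $\phi_{j,a}$ in place of $\phi_j$. The last factor of $G_j(I)$ preserves $S$ and $T(B)$ and permutes the $O^a(B)$ transitively, so they have equal dimensions. The $|I|\ge n/2$ subspaces $(O^a(B)/T(B))\otimes\phi_{j,a}$ are independent and lie in the image of $S$ in $(H^{\otimes j}/T(B))\otimes H$. This proves (\ref{slice-eq}).

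Let $A=I\setminus I'$ and $r=|A|+1>\theta n$. For $J\subseteq\{0,\ldots,j-1\}$ let $B^J$ be the box with $\{1\}$ in the positions of $J$ and with $A$ in the other positions. Write $O_J=O(B^J)$. For the full set $J$, the space $O_J$ consists of all the vectors $z$ in the hypothesis of (\ref{filling-eq}). For nonempty $J$ put
$$
W_J=T(B^J)+\sum_{J'\subsetneq J}O_{J'} .
$$
We claim that
\begin{equation}
\label{private-eq}
\dim O_J/(O_J\cap W_J)\le\frac{2\eta n^j}{r^{|J|}} .
\end{equation}

Let $B^+$ be the box with $A\cup\{1\}$ in the positions of $J$ and with $A$ elsewhere. For $\mathbf a\in(A\cup\{1\})^J$ let $B^{\mathbf a}$ have $\{a_i\}$ in each position $i\in J$ and $A$ elsewhere. The $r^{|J|}$ spaces $O(B^{\mathbf a})$ lie in $O(B^+)$. The subgroup $\Sym(A\cup\{1\})^J$ of $G_j(I)$ permutes them transitively and preserves $T(B^+)$. So each of them has the same dimension $e$ modulo the sum of $T(B^+)$ and all the others. Adding them to $T(B^+)$ one at a time, we gain at least $e$ dimensions at each step. By (\ref{slice-eq}) this gives $r^{|J|}e\le2\eta n^j$.

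For $\mathbf a=(1,\ldots,1)$ the space $O(B^{\mathbf a})$ is $O_J$. For any other $\mathbf a$ it lies in $O_{J'}$, where $J'=\{i\in J:a_i=1\}\subsetneq J$. Also $T(B^+)\subseteq T(B^J)+T(B^\emptyset)\subseteq W_J$. Hence the left hand side of (\ref{private-eq}) is at most $e$, and the claim follows.

Let $G=G_{j-1}(I')$. It fixes the elements of $A$, so $O_\emptyset$ is $G$-invariant. The subgroup $G^J$ of the elements that fix $1$ in all positions of $J$ has index at most $n^{|J|}$, and it preserves $O_J$ and $W_J$. Choose a $G^J$-invariant complement $C_J$ to $O_J\cap W_J$ in $O_J$, and put
$$
S'=O_\emptyset+\sum_{J\neq\emptyset}\ \sum_{g\in G/G^J}gC_J .
$$
This subspace is $G$-invariant. Since $\dim T(B^\emptyset)\le j\theta n^j$, the bounds (\ref{slice-eq}) and (\ref{private-eq}) give
$$
\dim S'\le j\theta n^j+2\eta n^j\sum_J(n/r)^{|J|}\le\bigl(j\theta+2\eta(1+1/\theta)^j\bigr)n^j .
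$$
Finally, $O_J\subseteq C_J+W_J$ and $T(B^J)\subseteq O_\emptyset+T_j$. By induction on $|J|$ we get $O_J\subseteq S'+T_j$ for every $J$. For the full set $J$ this is (\ref{filling-eq}).
\end{proof}

\section{Some corollaries}
\label{corollaries-sec}

We first return to coverings, the setting of~\cite{matd}. In this section $\beta(d,m)$ denotes the right hand side of the inequality in Theorem~\ref{main}.

\begin{corollary}
\label{torus-cover}
In every finite closed covering of $T^d$ of multiplicity at most $m+1$, some sets have an intersection $Z$ with $b(Z)\ge\beta(d,m)$.
\end{corollary}

\begin{remark}
For example, divide the torus into small cubes and color them in $m+1$ colors. The monochromatic components form such a covering. So there is a component, or a common boundary of several components, whose Betti numbers add up to at least $\beta(d,m)$, whatever the number of cubes.
\end{remark}

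\begin{proof}
Let $Z_i$ be the sets of the covering, and let $\Delta$ be the simplex whose barycentric coordinates $s_i$ are indexed by them. Consider the compact set
$$
X=\{(x,s)\in T^d\times\Delta: x\in Z_i\text{ whenever }s_i>0\}.
$$
Its projection onto $T^d$ is surjective and has simplices as fibers. By the Vietoris--Begle theorem it induces an isomorphism in \v Cech cohomology, so Theorem~\ref{main} applies to $X$. The projection of $X$ to $\Delta$ takes values in the $m$-skeleton, and its fibers are the intersections of the $Z_i$.
\end{proof}

Reflections, which are also used in~\cite{matd}, carry this over to the cube $Q=[0,1]^d$. For $S\subseteq\{1,\ldots,d\}$ let $Q_S$ be the union of the facets orthogonal to the axes in $S$. We define $b$ for a compact pair by relative cohomology.

\begin{corollary}
In every finite closed covering of $Q$ of multiplicity at most $m+1$, some sets have an intersection $Z$ with $\sum_Sb(Z,Z\cap Q_S)\ge\beta(d,m)$.
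\end{corollary}

\begin{proof}
Let $\rho\colon T^d\to Q$ be the product of the maps that fold a circle onto a segment. For one such map, the direct image of the constant sheaf $\mathbb R$ is the sum of the constant sheaf on $[0,1]$ and the constant sheaf on $(0,1)$ extended by zero. Hence $\rho_*\mathbb R$ is the sum over $S$ of the constant sheaves on $Q\setminus Q_S$ extended by zero. It follows that $b(\rho^{-1}Z)=\sum_Sb(Z,Z\cap Q_S)$ for every closed $Z\subseteq Q$. Now apply Corollary~\ref{torus-cover} to the preimage of the covering.
\end{proof}

The last corollary shows that the binomial coefficients appear in every range of degrees. This includes the degrees above $d/(m+1)$, where by Remark~\ref{restriction} all restrictions from the torus to the fibers may vanish.

\begin{corollary}
\label{degrees}
For every $m$ there is a constant $C$ with the following property. Let $d\ge2$, $\alpha\in(0,1)$, and let $f$ be a continuous map from $T^d$ to a metric space of dimension at most $m$. Then there are a fiber $Z$ and an integer $0\le\ell\le d$ such that
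$$
|\ell-\alpha d|\le C\sqrt{d\ln d},\qquad b_{\ell-m}(Z)+\dots+b_\ell(Z)\ge d^{-C}\binom d\ell .
$$
\end{corollary}

\begin{proof}
Suppose not, and use (\ref{main-eq}) with the numbers (\ref{graded-eq}). The terms with $|\ell-\alpha d|\le C\sqrt{d\ln d}$ contribute at most $C(m)(d+1)^{m+1}d^{-C}$ to its left hand side. By Hoeffding's tail bound for the binomial distribution, the other terms contribute at most $2d^{-2C^2}$. If $C$ is large enough in terms of $m$, this contradicts (\ref{main-eq}) for all $d\ge2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ala}
M.~Alagalingam. Doctoral thesis (on cohomological waist inequalities). Universit\"at Augsburg.

\bibitem{ap}
C.~Allday, V.~Puppe. \emph{Cohomological Methods in Transformation Groups}. Cambridge University Press, 1993.

\bibitem{bini}
D.~Bini. Relations between exact and approximate bilinear algorithms. Applications. \emph{Calcolo} 17 (1980), 87--97.

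\bibitem{gs}
P.~Gille, T.~Szamuely. \emph{Central Simple Algebras and Galois Cohomology}. Cambridge University Press, 2006.

\bibitem{grom2009}
M.~Gromov. Singularities, expanders and topology of maps. Part 1: Homology versus volume in the spaces of cycles. \emph{Geom. Funct. Anal.} 19 (2009), 743--841.

\bibitem{grom2010}
M.~Gromov. Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry. \emph{Geom. Funct. Anal.} 20 (2010), 416--526.

\bibitem{hoef}
W.~Hoeffding. A class of statistics with asymptotically normal distribution. \emph{Ann. Math. Statist.} 19 (1948), 293--325.

\bibitem{kalai}
G.~Kalai. Algebraic shifting. In: \emph{Computational Commutative Algebra and Combinatorics}, Adv. Stud. Pure Math. 33 (2002), 121--163.

\bibitem{kar}
R.\,N.~Karasev. An analogue of Gromov's waist theorem for coloring the cube. arXiv:1109.1078.

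\bibitem{matd}
M.~Matdinov. Size of components of a cube coloring. arXiv:1111.3911.

\bibitem{whitney}
H.~Whitney. \emph{Geometric Integration Theory}. Princeton University Press, 1957.

\end{thebibliography}

\end{document}
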